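# Critical norms at a Navier–Stokes singularity: a double-logarithmic rate and the endpoint space $\dot B^{-1}_{\infty,\infty}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a solution of the three-dimensional Navier–Stokes equations with $\|u\|_{L^\infty_tL^3_x}\le A$ satisfies $|u|\le \exp\exp(A^C)\,t^{-1/2}$. This removes one exponential from Tao's bound, and one logarithm from his blow-up rate, with no symmetry assumption. In dimensions $d\ge4$ we remove one exponential from Palasek's bound. We also extend the Escauriaza–Seregin–Šverák theorem to the largest critical space, in every dimension $d\ge3$: a solution bounded in $\dot B^{-1}_{\infty,\infty}$ is regular at each point where some sequence of rescalings of its final profile tends to zero. In particular, every norm $\dot B^{-1}_{\infty,q}$ with $q<\infty$ is unbounded at a singularity, with an explicit rate.

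## 1. Introduction

We consider the unforced equations
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla\pi=0,\qquad \operatorname{div}u=0,\qquad x\in\mathbb R^d,\quad d\ge3 .$$
A *regular solution* on a compact time interval is a smooth solution, bounded with all its derivatives, whose pressure is $\pi=R_iR_j(u_iu_j)\in BMO$. Such solutions satisfy Duhamel's formula. The class contains the classical finite-energy solutions and, at positive times, Kato's $L^d$ solutions.

We say that $u$ *blows up at* $T$ if it is regular on $[0,T']$ for all $T'<T$ and unbounded on $[0,T)$. Local existence in $L^\infty$ [GIM] then gives
$$\|u(t)\|_\infty\ge c(T-t)^{-1/2}.\tag{1.1}$$

For $d<p\le\infty$ write $X_{p,q}=\dot B^{-1+d/p}_{p,q}(\mathbb R^d)$. We have
$$L^d\subset X_{2d,d},\qquad L^{d,q}\subset X_{2d,q},\qquad X_{p,q}\subset X_{\infty,q}\subset X_{\infty,\infty}=\dot B^{-1}_{\infty,\infty}.$$
The last space contains $BMO^{-1}$ and every other Banach space of tempered distributions whose norm is invariant under translations and the Navier–Stokes scaling.

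### Previous results

*Qualitative results.* Escauriaza, Seregin and Šverák [ESS] proved that the $L^3$ norm is unbounded at a blow-up when $d=3$. Dong and Du [DD] treated $L^d$ for $d\ge4$; see also Dong and Wang [DW], who noted a gap in [DD, Lemma 3.2]. Phuc [Ph] treated $L^{3,q}$ with $q<\infty$. Gallagher, Koch and Planchon [GKP] (for $d=3$) and Li and Wang [LW] (for $d\geq4$) treated $X_{p,q}$ with $p,q<\infty$. For $d=3$, Seregin [Se] and Albritton [Al] showed that the $L^3$ norm and these Besov norms tend to infinity.

Albritton and Barker [AB] allowed $q=\infty$, with $d=3$ and $p<\infty$, when rescalings of $u(T)$ tend to zero. For $p=\infty$ the known criteria need a further hypothesis. Cheskidov and Shvydkoy [CS] assume small jumps in time. Wang and Zhang [WZ] and Li and Zhou [LZ] assume that one velocity component is bounded in a critical space with finite integrability exponent.

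*Quantitative results.* Tao [T] proved that $\|u\|_{L^\infty_tL^3_x}\le A$ implies $|u|\le\exp\exp\exp(A^C)t^{-1/2}$, which gives a triple-logarithmic blow-up rate. Palasek [P2] obtained four exponentials for $L^d$, $d\ge4$. Lorentz and Besov variants for $d=3$ are in [FHW, HNNZ]. Double exponentials were known under axial symmetry, or for critical norms weighted by the distance to an axis [P1, OP]. To our knowledge, the bounds of [T] and [P2] were the best available for general solutions in $L^\infty_tL^d_x$.

### New results

Let $\exp^{(k)}$ and $\log^{(k)}$ denote $k$-fold iterates, and put
$$k=k(d,p)=2+\mathbf 1_{\{d\ge4\}}+\mathbf 1_{\{p=\infty\}} .$$

**Theorem A.** *Let $d<p\le\infty$, $1\le q<\infty$ and $A\ge2$. If $u$ is regular on $[0,T]$ and $\sup_t\|u(t)\|_{X_{p,q}}\le A$, then*
$$\|\nabla^ju(t)\|_\infty\le\exp^{(k)}(A^C)\,t^{-(1+j)/2}\qquad(0<t\le T,\ j\ge0),$$
*where $C=C(d,p,q,j)$. Every solution that blows up at $T$ satisfies, with $c=c(d,p,q)>0$,*
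$$\limsup_{t\uparrow T}\frac{\|u(t)\|_{X_{p,q}}}{\big(\log^{(k)}\frac1{T-t}\big)^{c}}=\infty .$$

In particular, at a three-dimensional blow-up,
$$\limsup_{t\uparrow T}\frac{\|u(t)\|_{L^3}}{\big(\log\log\frac1{T-t}\big)^{c}}=\infty .$$
The numbers of exponentials compare as follows.

| Norm | Previously | Here |
|---|---|---|
| $L^3(\mathbb R^3)$ | 3 [T] | 2 |
| $L^d(\mathbb R^d)$, $d\ge4$ | 4 [P2] | 3 |
| $\dot B^{-1}_{\infty,q}(\mathbb R^3)$, $q<\infty$ | regularity not known | 3 |
| $\dot B^{-1}_{\infty,q}(\mathbb R^d)$, $q<\infty$, $d\ge4$ | regularity not known | 4 |

**Theorem B.** *Let $u$ be regular on $[0,T']$ for every $T'<T$, with $\sup_{t<T}\|u(t)\|_{\dot B^{-1}_{\infty,\infty}}\le A$. Then $u(T)=\lim_{t\uparrow T}u(t)$ exists in distributions, and the following hold.*

1. *If $r_nu(x_0+r_n\,\cdot\,,T)\to0$ in distributions for some sequence $r_n\downarrow0$, then $u$ is bounded near $(x_0,T)$.*
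2. *If $2^{-j}\|\dot\Delta_ju(T)\|_\infty\to0$ as $j\to+\infty$, then $u$ does not blow up at $T$.*
3. *If $u$ blows up at $T$ and $1\le q<\infty$, then for all $t$ close to $T$,*
$$\|u(t)\|_{\dot B^{-1}_{\infty,q}}\ge c(A,d,q)\Big(\log\frac1{T-t}\Big)^{1/q}.$$

Part 2 shows that $u\in L^\infty_tBMO^{-1}$ and $u(T)\in VMO^{-1}$ together exclude blow-up, so the one-component hypothesis of [WZ, LZ] is unnecessary. It also gives the Escauriaza–Seregin–Šverák theorem in every critical Banach space in which Schwartz functions are dense and whose closed unit ball is closed under distributional limits. Indeed, a bound in such a space puts $u(T)$ in the $\dot B^{-1}_{\infty,\infty}$-closure of the Schwartz class. A logarithmic lower bound of the type in part 3 was proved for the $L^3$ norm by Barker and Prange [BP], assuming a bound in $L^{3,\infty}(\mathbb R^3)$.

Theorem B does not exclude blow-up with bounded $\dot B^{-1}_{\infty,\infty}$ norm. It says that such a singularity leaves a trace in $u(T)$ at every small scale.

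Both theorems follow from a criterion at one scale. Fix a radial function $0\le\mu\in C_c^\infty(B_1)$ of integral one. Put $S_rf=r^{-d}\mu(\cdot/r)*f$ and $S_0f=f$. The vorticity is $\omega_{ij}=\partial_iu_j-\partial_ju_i$.

**Theorem C.** *Let $d<p\le\infty$ and $A\ge2$. There is $\kappa=1/\exp^{(k-1)}(A^{C})$, with $C=C(d,p)$, having the following property. Let $u$ be regular on $[0,T]$ with $\sup_t\|u(t)\|_{X_{p,\infty}}\le A$. If*
$$\lambda^2|S_\lambda\omega(\cdot,T)|\le\kappa\tag{1.2}$$
*on $\mathbb R^d$ for one $\lambda\in(0,\kappa\sqrt T]$, then $\|u(T)\|_\infty\le1/\lambda$. When $p=\infty$ the statement is local: if (1.2) holds on $B(x_0,\lambda/\kappa)$, then $|u(\cdot,T)|\le1/\lambda$ on $B(x_0,\lambda)$.*

### Method

As in [T], we show that a concentration forces a trace at the final time at every larger scale, and then count scales. Tao applies backward uniqueness in a regular annulus around the concentration. That annulus is found by pigeonholing and may be exponentially far away, which costs one exponential. We instead move a regular region until it meets some concentration.

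For $p<\infty$ the region is a half-space. We pigeonhole the time after which it is regular, at polynomial cost (§5).

For $p=\infty$ there is no spatial decay to start from. We start in a small regular ball supplied by the energy inequality and enlarge it by a continuity argument (§6). This needs a Carleman estimate on a heat ball that tolerates a critical singular drift at the boundary and has no loss in the radius (Lemma 3.3).

Several ingredients are adapted from earlier work. Backward uniqueness in a half-space is due to [ESS]. Lemma 3.1 is the usual commutator argument, as in [ESS, T]. For $d=3$, Seregin and Zhou [SZ] showed that a $\dot B^{-1}_{\infty,\infty}$ bound controls the scaled energies. The regular slabs and tubes in §4 are analogues of the epochs in [T] and the slices in [P2]. We prove the versions we need.

## 2. Local estimates

Constants $c,C$ depend only on $d$, and on $p,q$ where these occur. Since $A\ge2$, constants can be absorbed into powers of $A$. Write $P=\partial_t-\Delta$, $z=(x,t)$, $B_r=B(0,r)$, $Q(z_0,r)=B(x_0,r)\times(t_0-r^2,t_0]$, and
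$$u^{z_0,r}(x,t)=r\,u(x_0+rx,t_0+r^2t).$$

We use two standard consequences of the Littlewood–Paley decomposition [BCD]:
$$\|S_rf\|_p\le Cr^{-1+d/p}\|f\|_{X_{p,\infty}},\tag{2.1}$$
$$4^{-n}\|\nabla S_{2^{-n}}f\|_\infty\le C\sum_{j\in\mathbb Z}2^{-|j-n|}\,2^{-j}\|\dot\Delta_jf\|_\infty .\tag{2.2}$$
Let $\mathbb P$ be the Leray projection. The kernels of $e^{t\Delta}\mathbb P\operatorname{div}$ and $S_\eta e^{t\Delta}\mathbb P\operatorname{div}$ are bounded, respectively, by
$$C(\sqrt t+|x|)^{-d-1}\qquad\text{and}\qquad C(\eta+|x|)^{-d-1}.\tag{2.3}$$

Our basic hypothesis is
$$\|S_ru(t)\|_\infty\le A/r\quad\text{for all }r>0\text{ and all }t.\tag{H}$$
It is invariant under $u\mapsto u^{z_0,r}$. Let $\mathcal C(A)$ be the class of regular solutions on $[-10,0]$ that satisfy (H).

Let $\mathcal M$ be the maximal operator over balls of radius at most $1$. We have
$$\partial_rS_ru_j(x)=-\int\mu(y)y_i\,\partial_iu_j(x-ry)\,dy=-\int\mu(y)y_i\,\omega_{ij}(x-ry)\,dy .$$
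The second equality holds because $y\mu(y)$ is the gradient of a compactly supported function and $\partial_ju$ is divergence free. Integrating in $r$ gives
$$|u-S_\eta u|\le C\eta\,\mathcal M(\nabla u)\qquad(\eta\le1).\tag{2.4}$$
Under (H), it also gives, for $0<\eta\le\rho$,
$$|S_\eta u(x)|\le \frac A\rho+C\eta^{1-d}\|\omega\|_{L^1(B(x,\rho))},\qquad |u(x)|\le\frac A\rho+\rho\|\omega\|_{L^\infty(B(x,\rho))}.\tag{2.5}$$

The vorticity equation $P\omega_{ij}+u\cdot\nabla\omega_{ij}+\partial_iu_l\,\omega_{lj}+\omega_{il}\,\partial_ju_l=0$ gives
$$|P\omega|\le|u||\nabla\omega|+2|\nabla u||\omega|.\tag{2.6}$$

The following is Serrin's interior estimate [Sr].

**Lemma 2.1.** *If a smooth solution satisfies $|u|\le a\le1$ in $Q(0,1)$, then $|\nabla^ju|+|\partial_t\omega|\le C_ja$ in $Q(0,1/2)$.*

*Proof.* The function $P\omega$ is a combination of second derivatives of $u\otimes u$, and $\Delta u_j=\partial_i\omega_{ij}$. Suppose that $u,\dots,\nabla^nu$ are $O(a)$ in $L^r$ of some cylinder, for every finite $r$. By the parabolic Calderón–Zygmund estimate, $\nabla^n\omega$ is the sum of a function that is $O(a)$ in $L^r$ and a caloric function. The caloric part is $O(a)$ in $L^r_tW^{-1,r}_x$, hence pointwise in a smaller cylinder. The elliptic equation then bounds $\nabla^{n+1}u$ in $L^r$.

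By induction, all $\nabla^nu$ and $\partial_t\nabla^n\omega$ are $O(a)$ in $L^r_{\rm loc}$. Sobolev embedding bounds $\nabla^n\omega$ pointwise. The two equations then bound $\nabla^nu$ and $\partial_t\omega$. ∎

Put $W(x)=(1+|x|^2)^{-(d+1)/2}$ and
$$\mathcal E(t)=\int|u|^2W\,dx,\qquad\mathcal D(t)=\int|\nabla u|^2W\,dx .$$

**Lemma 2.2.** *If $u\in\mathcal C(A)$, then*
$$\mathcal E'+\mathcal D\le CA^2\mathcal E,\qquad\sup_{[-3,0]}\mathcal E\le CA^4,\qquad\int_{-3}^0\mathcal D\,dt\le CA^6 .$$

*Proof.* By (2.4) and (H), $|u|\le C\eta\mathcal M(\nabla u)+A/\eta$ for all $\eta\le1$. Take $\eta=\min\{1,(A/\mathcal M(\nabla u))^{1/2}\}$. This gives $|u|^4\le CA^2(\mathcal M(\nabla u)^2+|u|^2)$. The weight $W$ is comparable to a constant on each ball of bounded radius, so $\mathcal M$ is bounded on $L^2(W)$. Hence
$$\mathcal F:=\int|u|^4W\le CA^2(\mathcal D+\mathcal E).\tag{2.7}$$

For $n\in\mathbb Z^d$, split $u\otimes u$ into its parts inside and outside $B(n,2d)$. The Calderón–Zygmund theorem and the gradient bound for the kernel give constants $c_n$ with
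$$\|\pi-c_n\|_{L^2(B(n,d))}\le C\|u\|^2_{L^4(B(n,2d))}+C\int|u|^2W(y-n)\,dy\le C\Big(\int|u|^4W(y-n)\,dy\Big)^{1/2}.$$
Take a lattice partition of unity $\chi_n$ subordinate to the balls $B(n,d)$. Then
$$\Big|\int Wu\cdot\nabla\pi\Big|=\Big|\sum_n\int(\pi-c_n)\,u\cdot\nabla(\chi_nW)\Big|\le C(\mathcal E\mathcal F)^{1/2},$$
by Cauchy–Schwarz and the bound $\sum_nW(n)W(y-n)\le CW(y)$.

Since $|\nabla W|+|\Delta W|\le CW$, the energy identity and (2.7) yield
$$\mathcal E'+2\mathcal D\le C\mathcal E+C(\mathcal E\mathcal F)^{1/2}\le\mathcal D+CA^2\mathcal E .$$
This is the first claim. Also $\mathcal E^2\le C\mathcal F\le CA^2(\mathcal D+\mathcal E)$, so $\mathcal E'\le CA^2\mathcal E-cA^{-2}\mathcal E^2$. This forces $\mathcal E\le CA^4$ after one unit of time, whatever the initial value. Integrating the first claim gives the third. ∎

**Lemma 2.3.** *There is $\varepsilon_1=A^{-C}$ such that, if $u\in\mathcal C(A)$ and $\int_{-1}^0\mathcal E\,dt\le\varepsilon_1$, then $|u(0,0)|\le1$.*

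*Proof.* Put $e(r)=r^{-d}\int_{-r^2}^0\int|u|^2W(x/r)\,dx\,dt$ and $e=e(1)$. By the differential inequality in Lemma 2.2,
$$\sup_{[-3/4,0]}\mathcal E+\int_{-3/4}^0\mathcal D\le CA^2e .$$
Duhamel's formula from time $-3/4$ and (2.3) give, for $\eta\le1$,
$$|S_\eta u|\le CAe^{1/2}+C\eta^{-d-1}e\quad\text{on }B_1\times[-\tfrac14,0].$$

Let $\theta\le1/2$. Outside $B_1$ use $W(x/\theta)\le C\theta^{d+1}W(x)$. Inside $B_1$ write $u=(u-S_\eta u)+S_\eta u$ and use (2.4). We obtain
$$e(\theta)\le C\theta^3A^2e+C\theta^{-d}\eta^2A^2e+C\theta^2\big(A^2e+\eta^{-2d-2}e^2\big).$$
Choose $\eta=\theta^{(d+2)/2}$ and $\theta=cA^{-4}$ with $c$ small. If $e\le\eta^{2d+2}$, then $e(\theta)\le CA^2\theta^2e\le\theta^{3/2}e$. Rescaling and iterating gives $e(\theta^n)\le\theta^{3n/2}e$.

For $\theta^{2n+2}\le|t|\le\theta^{2n}$ we have $(|t|^{1/2}+|x|)^{-d-1}\le\theta^{-(n+1)(d+1)}W(x/\theta^n)$. Duhamel's formula therefore gives
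$$|u(0,0)|\le CAe^{1/2}+C\theta^{-d-1}\sum_{n\ge0}\theta^{-n}e(\theta^n)\le CAe^{1/2}+C\theta^{-d-1}e .$$
This is at most $1$ when $e\le A^{-C}$. ∎

**Corollary 2.4.** *There are $M=A^{C}\ge A$ and $\eta=A^{-C}$ such that, if $u\in\mathcal C(A)$ and $|u(0,0)|>1$, then*
$$\int_{-1}^0\int_{B_M}|S_\eta u|^2>\frac1M\qquad\text{and}\qquad\int_{-1}^0\int_{B_M}|\omega|>\frac1M .$$

*Proof.* Apply Lemma 2.3, (2.4), and Lemma 2.2 together with its spatial translates. For $R\ge1\ge\eta$ they give
$$\varepsilon_1<C\eta^2A^6+CA^4R^{-1}+2\int_{-1}^0\int_{B_R}|S_\eta u|^2W .$$
If $R$ and $\eta^{-1}$ are large powers of $A$, the last integral exceeds $\varepsilon_1/4$. This gives the first claim.

On $B_R$, (2.5) and $|S_\eta u|\le A/\eta$ imply
$$|S_\eta u|^2\le A^2R^{-2}+CA\eta^{-d}\|\omega\|_{L^1(B_{2R})}.$$
We may assume $A^2R^{-2}\int W\le\varepsilon_1/8$. The second claim follows. ∎

We keep this $M$ from now on. For $0<\sigma\le1/2$, a *$\sigma$-cell* is the product of a closed cube of the grid $\sigma\mathbb Z^d$ and an interval $[-(j+1)\sigma^2,-j\sigma^2]$, $j\ge0$. It is *bad* if $|u|>1/\sigma$ at one of its points.

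**Lemma 2.5.** *If $u\in\mathcal C(A)$, at most $A^C\sigma^{2-d}$ bad $\sigma$-cells meet $B_{8M}\times[-1,0]$.*

*Proof.* In each such cell choose $z=(x,t)$ with $|u(z)|>1/\sigma$. Corollary 2.4 for $u^{z,\sigma}$ and Cauchy–Schwarz give
$$\int_{t-\sigma^2}^t\int_{B(x,M\sigma)}|\nabla u|^2\ge cM^{-d-2}\sigma^{d-2}.$$
These cylinders overlap at most $CM^d$ times and lie in $B_{CM}\times[-2,0]$. By Lemma 2.2, the integral of $|\nabla u|^2$ over that set is at most $CA^6M^d$. ∎

## 3. Carleman estimates

**Lemma 3.1.** *Let $s=\mathrm{const}-t$, and let $w$ be a smooth vector-valued function on $\mathbb R^d\times(-\infty,t_1]$, supported where $1/100\le s\le4$. Let $\phi$ and $\beta>0$ be smooth near its support. Assume that $w$ has compact support, or that all the integrands below have Gaussian decay in $x$. Define*
$$V=\phi_t+|\nabla\phi|^2,\qquad G=(sV)_t+2s\nabla\phi\cdot\nabla V-s\Delta^2\phi,$$
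$$H=\beta^2(\phi_t+2|\nabla\phi|^2)+\operatorname{div}(\beta^2\nabla\phi)+\tfrac12\Delta(\beta^2).$$
*Suppose that $D^2\phi\ge-I/(4s)$ and $G\ge c_*\max(\beta^4,H)$ on the support of $w$, with $c_*>0$. Then*
$$\iint e^{2\phi}\big(G|w|^2+\beta^2|\nabla w|^2\big)\le C(c_*)\Big(\iint e^{2\phi}|Pw|^2+\int_{t=t_1}V_+e^{2\phi}|w|^2\Big).$$

*Proof.* Put $v=e^\phi w$. Then $e^\phi Pw=P_1v+P_2v$, where
$$P_1=\partial_t+2\nabla\phi\cdot\nabla+\Delta\phi,\qquad P_2=-\Delta-V .$$
Let $\mathcal N(t)=\int(|\nabla v|^2-V|v|^2)\,dx$. Integration by parts in $x$ gives
$$2\int P_1v\cdot P_2v=\mathcal N'+\int4D^2\phi(\nabla v,\nabla v)+\int(V_t+2\nabla\phi\cdot\nabla V-\Delta^2\phi)|v|^2 .$$
Multiply by $s$, and use $s'=-1$ and the Hessian bound. The result is
$$2s\int P_1v\cdot P_2v\ge(s\mathcal N)'+\int G|v|^2 .$$
Since $\mathcal N(t_1)\ge-\int V_+|v|^2$, we get
$$\iint\big(s|P_2v|^2+G|v|^2\big)\le4\iint e^{2\phi}|Pw|^2+4\int_{t=t_1}V_+|v|^2 .$$
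Another integration by parts gives
$$\int\beta^2e^{2\phi}|\nabla w|^2=\int\beta^2v\cdot P_2v+\int H|v|^2\le\int|P_2v|^2+\int(\beta^4+H)|v|^2 .$$
The last two estimates prove the lemma. ∎

For weights $\phi=-|x|^2/(8s)+b(t)x_1+a(t)$, a direct computation gives
$$\begin{aligned}\phi_t+2|\nabla\phi|^2&=(b'-b/s)x_1+2b^2+a',\\ G&=(sb''-2b')x_1+4sbb'-2b^2+(sa')'.\end{aligned}\tag{3.1}$$

Call a function $f$ **$\delta$-negligible on** $U$ if there is $\lambda\in[0,\delta]$ with $|S_\lambda f|\le\delta$ on $U$. In that case
$$|f(x)|\le\delta+\delta\sup_{B(x,\delta)}|\nabla f|\qquad(x\in U).\tag{3.2}$$
Under $u\mapsto u^{z_0,r}$ with $r\le1$, a $\delta$-negligible vorticity becomes $(\delta/r)$-negligible on the rescaled set.

In the rest of this section $u$ is a regular solution, and (H) is not needed.

**Lemma 3.2 (half-space).** *There are $\alpha,L_0>0$, depending only on $d$, with the following property. Let $L\ge L_0$. Suppose that $|u|\le t^{-1/2}$ on $\{x_1>-2\}\times(0,1]$ and that $\omega(\cdot,1)$ is $e^{-4L^2}$-negligible on $\{x_1>-2\}$. Then*
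$$|\omega|\le e^{-\sqrt L}\quad\text{on }B(3e_1,1)\times[L^{-\alpha},1].$$

*Proof.* For $x_1\ge-5/4$, Lemma 2.1 gives $|\nabla^ju|\le C_jt^{-(1+j)/2}$ and $|\partial_t\omega|\le Ct^{-2}$. By (2.6) and (3.2), for $x_1\geq-1$,
$$|P\omega|\le C(t^{-1/2}|\nabla\omega|+t^{-1}|\omega|),\qquad|\omega(x,1)|\le Ce^{-4L^2}.$$

Let $m\ge6$ be a constant to be fixed. Put
$$s=2-t,\quad b=Lt^m,\quad\phi=-\frac{|x|^2}{8s}+bx_1,\quad\beta^2=\frac m{2t},\quad t_-=\Big(\frac{2m}L\Big)^{1/(m+1)} .$$
For $t_-\le t\le1$ we have $tb\ge2m$, and
$$\frac{m^2b}{2t^2}\le sb''-2b'\le\frac{2m^2b}{t^2},\qquad4sbb'-2b^2\ge\frac{2mb^2}t,\qquad0\le b'-\frac bs\le\frac{mb}t .$$
For $x_1\ge-1$, (3.1) therefore gives
$$G\ge\frac{m^2b}{2t^2}(x_1)_++\frac{mb^2}t\ge\max(\beta^4,H).$$

Let $w=\chi_1(x_1)\chi_2(t)\omega$, where $\chi_1$ rises from $0$ to $1$ on $[-1,0]$ and $\chi_2$ rises from $0$ to $1$ on $[t_-,2t_-]$. On the support of $w$,
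$$|Pw|\le C(t^{-1/2}|\nabla w|+t^{-1}|w|)+Ct_-^{-2}\,\mathbf 1_{\{x_1\le0\}\cup\{t\le2t_-\}},$$
with $C$ independent of $m$. Fix $m=m(d)$ so large that Lemma 3.1 absorbs the first term.

We estimate the remaining terms. We have $\int e^{2\phi}dx\le Ce^{4sb^2}$ and $\int_{x_1\le0}e^{2\phi}dx\le C$. Also $t_-^{-1}\le L^{1/7}$, and $b\le CL^{1/7}$ for $t\le2t_-$. At $t=1$ we have $V_+\le CL^2$, so the boundary term is at most $CL^2e^{4L^2}e^{-8L^2}$. For large $L$ it follows that
$$\iint e^{2\phi}|w|^2\le e^{\sqrt L}.$$

Put $\alpha=1/(4m)$. For large $L$, on $B(3e_1,2)\times[L^{-\alpha}/2,1]$ we have $w=\omega$ and $2\phi\ge cL^{3/4}$. So the integral of $|\omega|^2$ over this set is at most $\exp(\sqrt L-cL^{3/4})$.

On the same set $\omega$ is $CL$-Lipschitz in $(x,t)$. If the conclusion failed at some point, the integral would thus be at least $e^{-C\sqrt L}$. This is impossible for large $L$. ∎

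For $R\ge1$ and $s_0\in[1/100,1]$, define
$$s=s_0-t,\qquad g(s)=2\sqrt s-s=1-(\sqrt s-1)^2,\qquad\psi=\frac{R^2g(s)-|x|^2}{8s}.\tag{3.3}$$
We call $\Omega=\{t\le0,\ \psi>0\}$ a *heat ball*. In $\Omega$ we have $s<4$, $|x|<R$ and $\psi\le\frac52R^2$.

**Lemma 3.3 (heat ball).** *There are $\varepsilon_0\in(0,1/10)$ and $c_0,C_0>0$, depending only on $d$, with the following property. Let $N\ge1$. Suppose that*
$$|u|\le\varepsilon_0+NR/\psi\quad\text{in }\Omega,$$
*and that $\omega(\cdot,0)$ is $e^{-4R^2}$-negligible on $\{\psi(\cdot,0)>0\}$. Then*
$$|\omega|\le R^2e^{-c_0\psi}\quad\text{in }\Omega\cap\{\psi\ge C_0N^2\}.$$

*Proof.* Put $m=N^2/\varepsilon_0^2$. We work where $\psi\ge\Gamma m$. The large constant $\Gamma=\Gamma(d)$ is chosen first, and $\varepsilon_0$ afterwards. Until $\varepsilon_0$ is fixed, no constant depends on $m$ or $\varepsilon_0$.

For $|x|\le2R$ and $s_0\le s\le5$,
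$$|\nabla\psi|+|\nabla\psi_t|\le CR,\qquad|\psi_t|+|\psi_{tt}|\le CR^2,\qquad D^2\psi=-I/(4s).\tag{3.4}$$

*Step 1: the weight.* Set
$$\phi=f(\psi),\qquad f(y)=y-m\log(y/m),\qquad\beta^2=1+mR^2/\psi^2 .$$
Then $\psi/2\le\phi\le\psi$, $1-\Gamma^{-1}\le f'\le1$, $f''=m/\psi^2$ and $\beta^2\le2R^2$. In particular $D^2\phi\ge-I/(4s)$.

For a constant $\nu$, let $V^\nu=\nu\psi_t+\nu^2|\nabla\psi|^2$ and $G^\nu=(sV^\nu)_t+2s\nu\nabla\psi\cdot\nabla V^\nu$. By (3.4), $G^\nu$ is a cubic polynomial in $\nu$ with coefficients $O(R^2)$. By (3.1),
$$G^1=\tfrac1{16}R^2s^{-3/2},\qquad\psi_t+2|\nabla\psi|^2=\tfrac18R^2s^{-3/2}.$$
The chain rule gives
$$G=G^\nu\big|_{\nu=f'(\psi)}+sf''\,\big(\psi_t+2f'|\nabla\psi|^2\big)^2-s\Delta^2\phi .$$
Since $\psi\le\frac52R^2$,
$$|\Delta^2\phi|\le C\big(|f''''|R^4+|f'''|R^2+|f''|\big)\le CmR^4/\psi^4 .$$
For large $\Gamma$ we conclude that
$$G\ge cR^2+cmR^4/\psi^2=cR^2\beta^2 .$$
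Moreover, $|\nabla\beta^2|\le CR\beta^2$, $|\Delta\beta^2|\le CR^2\beta^2$ and $|\phi_t|+|\nabla\phi|^2+|\Delta\phi|\le CR^2$. Hence $\max(\beta^4,H)\le CR^2\beta^2$, and Lemma 3.1 applies with $c_*=c_*(d)$.

*Step 2: the coefficients.* Let $\psi(z)\ge\Gamma m$. By (3.4), $\psi$ varies by at most $C$ on $Q(z,1/R)$. So $|u|\le4\varepsilon_0\beta(z)\le R$ there. By Lemma 2.1, on $Q(z,1/(2R))$,
$$|\nabla u|\le C\varepsilon_0\beta(z)R,\qquad|\omega|\le CR^2,\qquad|\nabla\omega|\le CR^3,\qquad|\partial_t\omega|\le CR^4 .\tag{3.5}$$
It follows from (2.6) that, where $\psi\ge\Gamma m$,
$$|P\omega|\le C\varepsilon_0\beta\,(|\nabla\omega|+R|\omega|).\tag{3.6}$$
At $t=0$, (3.2) gives $|\omega|\le CR^3e^{-4R^2}$ in the same region.

*Step 3: localization.* This step avoids a loss of a power of $R$. Fix $z_0\in\Omega$ with $\psi_0:=\psi(z_0)\ge10\Gamma m$. Put
$$\varrho=\big(\psi_0^2+R^2|x-x_0|^2+R^4(t-t_0)^2\big)^{1/2},\qquad\zeta=\varrho^{-d-1}.$$
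By (3.4), $\psi\le C\varrho$, so $R/\varrho\le CR/\psi\le C\varepsilon_0\beta$. Therefore
$$|\nabla\zeta|\le C\varepsilon_0\beta\zeta,\qquad|P\zeta|\le C\varepsilon_0\beta R\zeta .$$
Thus $\zeta\omega$ also satisfies (3.6). Note also that $\int\zeta^2dx\le CR^{-d}$ and $\iint\zeta^2\le CR^{-d-2}$.

Let $w=\chi(\psi)\zeta\omega$, where $\chi$ rises from $0$ to $1$ on $[\Gamma m,\Gamma m+1]$. By (3.4)–(3.6),
$$|Pw|\le C\varepsilon_0\beta(|\nabla w|+R|w|)+CR^4\zeta\,\mathbf 1_{\{\Gamma m\le\psi\le\Gamma m+1\}} .$$
Fix $\varepsilon_0$ so small that Lemma 3.1 absorbs the first term. The boundary term is at most $CR^2e^{5R^2}R^6e^{-8R^2}R^{-d}\le CR^{-d}$. Hence
$$R^2\iint e^{2\phi}\beta^2|w|^2\le Ce^{2\Gamma m}R^{6-d}.$$

On $Q=Q(z_0,1/(2R))$ we have $\chi=1$, $\beta\ge cR/\psi_0$, $\zeta\ge c\psi_0^{-d-1}$ and $2\phi\ge\psi_0-C$. Therefore
$$R^{d+2}\iint_Q|R^{-2}\omega|^2\le C\psi_0^{2d+4}e^{2\Gamma m-\psi_0}\le Ce^{-\psi_0/2}.$$
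By (3.5), $R^{-2}\omega$ is bounded and $C$-Lipschitz in the variables $(Rx,R^2t)$. So $|R^{-2}\omega(z_0)|^{d+3}\le Ce^{-\psi_0/2}$. This proves the lemma, with $c_0$ small and $C_0$ large. ∎

**Corollary 3.4 (doubling).** *There are $c_1\in(0,1)$ and $C_1$ with the following property. Let $\rho,\sigma>0$, $K\ge C_1(1+\rho^2/\sigma^2)$ and $I=[t-h,t+h]$, where $h=60\rho^2/K$. Suppose that*
$$|u|\le1/\sigma\ \text{ on }B(y,3\rho)\times I,\qquad\rho^2|\omega|\le e^{-K}\ \text{ on }B(y,\rho)\times I .$$
*Then $(2\rho)^2|\omega(\cdot,t)|\le e^{-c_1K}$ on $B(y,2\rho)$.*

*Proof.* Put $R=\sqrt K/2$ and $\ell=\rho/(0.45R)$. Then $3\ell^2\le h$, and $\ell\le\min(\rho,\varepsilon_0\sigma)$ if $C_1$ is large. Apply Lemma 3.3 to $u^{(y,\,t+0.99\ell^2),\,\ell}$ with $N=1$ and $s_0=1/100$. Its hypotheses hold because $g(1/100)=0.19<0.45^2$.

The original time $t$ corresponds to $s=1$, where $\psi\ge R^2/50$ for $|x|\le0.9R$. Thus $\ell^2|\omega(\cdot,t)|\le R^2e^{-c_0R^2/50}$ on $B(y,2\rho)$. Since $2\rho/\ell\le R$ and $R$ is large, the claim follows. ∎

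## 4. Unique continuation without pointwise bounds

**Proposition 4.1.** *There is $K=K(A)\ge A$, of the form $A^C$ if $d=3$ and $\exp(A^C)$ if $d\ge4$, with the following property. If $u\in\mathcal C(A)$, $|x'|\le A$ and*
$$|\omega|\le e^{-K}\quad\text{on }B(x',1)\times[-1,0],$$
*then $|u(0,0)|\le1$.*

*Proof.* Let $\sigma$ be a large negative power of $A$. We will show that $|\omega|\le\sigma$ on $B_M\times[-1,0]$ outside a set of measure at most $A^C\sigma$, where this $C$ does not depend on $\sigma$. Cauchy–Schwarz and Lemma 2.2 then give
$$\int_{-1}^0\int_{B_M}|\omega|\le A^{C}\sigma^{1/2}\le1/M$$
for a suitable choice of $\sigma$, and Corollary 2.4 finishes the proof.

Write $I_t=[t-\sigma^2,t+\sigma^2]$. We may discard the times for which $I_t\not\subset[-1,0]$.

*Chains.* Consider balls $B(y_j,\rho_j)$, $0\le j\le n$, with $\sigma/3\le\rho_j\le4M$, such that:

- $B(y_0,\rho_0)\subset B(x',1)$;
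- $B(y_{j+1},\rho_{j+1})\subset B(y_j,2\rho_j)$ for $j<n$;
- $|u|\le1/\sigma$ on $B(y_j,3\rho_j)\times I_t$ for $j<n$.

Suppose that
$$c_1^nK\ge CnM^2\sigma^{-2}.\tag{4.1}$$
Then Corollary 3.4 and induction give
$$\rho_j^2|\omega|\le\exp(-c_1^jK)\quad\text{on }B(y_j,\rho_j)\times\{t':|t'-t|\le(1-j/n)\sigma^2\}.$$
In particular $|\omega(\cdot,t)|\le\sigma$ on the last ball.

*The case $d=3$.* By Lemma 2.5, at most $A^C\sigma^{-1}$ bad cells meet $B_{8M}\times[-1,0]$. So, outside a set of times of measure $A^C\sigma$, we have $|u|\le1/\sigma$ on $B_{8M}\times I_t$. For these times take $y_j=x'$ and $\rho_j=2^j$, stopping when $\rho_n\ge2M$. The last ball contains $B_M$, and $n\le C\log M$. Thus (4.1) holds with $K=A^C$.

*The case $d\ge4$.* For $y\in B(x',1/2)$, call a point $(x,t)\in B_M\times[-1,0]$ *obstructed* if a bad cell meets the product of $I_t$ with the $\sigma$-neighborhood of the segment $[y,x]$.

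A bad cell with spatial center $\xi$ obstructs a set of measure at most
$$C\sigma^2M^d\big(\sigma/|\xi-y|\big)^{d-1},$$
because $x$ must lie in a cone with vertex $y$ and aperture $C\sigma/|\xi-y|$. The average of this quantity over $y$ is at most $CM^d\sigma^{d+1}$. By Lemma 2.5, we can therefore fix $y$ so that the obstructed set has measure at most $A^C\sigma^3$.

For an unobstructed point, take balls of radius $\sigma/3$ along $[y,x]$, with $n\le CM/\sigma$. Then (4.1) holds with $K=\exp(A^C)$. ∎

## 5. Finite $p$: moving a half-space

**Proposition 5.1.** *Let $d<p<\infty$. Let $u$ be regular on $[-20,0]$ and satisfy (H) and*
$$\|S_ru(t)\|_p\le Ar^{-1+d/p}\quad\text{for all }r>0\text{ and all }t.$$
*Let $\delta=1/\exp^{(k-1)}(A^C)$ with $C=C(d,p)$ large. If $\omega(\cdot,0)$ is $\delta$-negligible on $\mathbb R^d$, then $\|u(0)\|_\infty\le2$.*

*Proof. Step 1: few slabs are active.* Call $a\in\mathbb Z$ *active* if $|u|>1$ somewhere in $\{a\le x_1<a+1\}\times[-1,0]$. At such a point $(x,t)$, Corollary 2.4 and Hölder's inequality give
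$$\int_{-2}^0\int_{B(x,M)}|S_\eta u|^p\ge A^{-C}.$$
The integral over $\mathbb R^d\times[-2,0]$ is at most $2(A/\eta)^p$. Balls chosen for different values of $a$ overlap at most $2M+2$ times. So there are at most $J=A^C$ active integers.

*Step 2: choice of the half-space.* Suppose that $\|u(0)\|_\infty>2$. For $a\in\mathbb Z$ define
$$\tau(a)=\max\Big\{-1,\ \sup_{x_1\ge a,\ -1\le t\le0}\big(t-|u(x,t)|^{-2}\big)\Big\}.$$
This function is nonincreasing. It exceeds $-1/4$ for very negative $a$ and equals $-1$ for large $a$. Also $\tau(a)=\tau(a+1)$ unless $a$ is active. Hence, for some $a$,
$$\tau(a)-\tau(a+1)>\gamma:=\frac1{2J}.$$

Put $t_0=\tau(a+1)$. By the definition of $\tau$,
$$|u(x,t)|\le(t-t_0)^{-1/2}\qquad\text{for }x_1\ge a+1,\ t_0<t\le0 .\tag{5.1}$$
There is also a point $z_*=(x_*,t_*)$ with $a\le(x_*)_1<a+1$ and $t_*-|u(z_*)|^{-2}>t_0+\gamma$. Define $\ell,r>0$ by $\ell^2=-t_0$ and $r^2=t_*-t_0-\gamma/2$. Then
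$$\gamma/2\le r^2\le\ell^2\le1,\qquad r|u(z_*)|>1 .\tag{5.2}$$

*Step 3: contradiction.* Put $A'=A+6\sqrt{2/\gamma}$ and
$$L=\max\{L_0,\ (2/\gamma)^{1/\alpha},\ K(A')^2\}.$$
Since $A'\le A^C$, our choice of $\delta$ ensures $\delta/\ell\le e^{-4L^2}$. By (5.1), Lemma 3.2 applies to $u^{(x_*+3e_1,\,t_0),\,\ell}$. It gives
$$\ell^2|\omega|\le e^{-K(A')}\quad\text{on }B\big(x_*+(3+3\ell)e_1,\ \ell\big)\times[t_0+\gamma/2,\,0].$$

Recall that $t_*-r^2=t_0+\gamma/2$ and $r\le\ell$. So the vorticity of $u^{z_*,r}\in\mathcal C(A')$ is at most $e^{-K(A')}$ on $B(x',1)\times[-1,0]$, for a point with $|x'|\le6/r\le A'$. Proposition 4.1 gives $r|u(z_*)|\le1$. This contradicts (5.2). ∎

## 6. The endpoint: expanding a heat ball

In this section $u$ is regular on $[-20,0]$ and satisfies (H), and $K=K(A)$.

**Lemma 6.1.** *There are $\theta\in(0,1/100)$ and $D_0\ge1/\varepsilon_0$, with $\theta^{-1},D_0\le K^C$, having the following property. Let $D\ge D_0$. Suppose that $|u|\le\varepsilon_0$ on $B_D\times[-3,0]$ and that $\omega(\cdot,0)$ is $e^{-16D^2}$-negligible on $B_{2D}$. Then*
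$$|u|\le2\varepsilon_0\quad\text{on }B_{(1+\theta)D}\times[-3\theta^2,0].$$

It is essential for the iteration below that $\theta$ does not depend on $D$.

*Proof.* Put $N=4A$. Choose $\psi_1\le CA^2$ such that $\psi_1\ge2C_0N^2$ and $y^2e^{-c_0y/2}\le1$ for all $y\ge\psi_1$. Choose $1\le\Lambda\le K^C$ such that
$$\Lambda\ge64\psi_1,\qquad\Lambda^2e^{-c_0\Lambda/64}\le e^{-K}.$$
Set
$$\theta=(12\Lambda)^{-2},\qquad D_0=\max\{\Lambda/\theta,\ 16N/(\theta\varepsilon_0)\}.$$

For $D\le R\le(1+2\theta)D$, let $\psi=\psi_R$ be given by (3.3) with $s_0=1$. Define
$$F(R)=\max_{\overline B_{2D}\times[-3,0]}(|u|-\varepsilon_0)_+\,(\psi_R)_+/R .$$
This function is continuous, and $F(D)=0$. We claim that
$$F(R)\le N\ \Longrightarrow\ F(R)\le N/2 .\tag{6.1}$$

Assume $F(R)\le N$. Lemma 3.3 gives
$$|\omega|\le R^2e^{-c_0\psi}\quad\text{where }\psi\ge\psi_1/2 .\tag{6.2}$$
Let $z=(x,t)$ satisfy $\psi(z)>0$ and $|u(z)|>\varepsilon_0$. It suffices to prove that $|u(z)|\le2AR/\psi(z)$.

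*Case 1: $\psi(z)\ge\psi_1$.* Put $\rho=\psi(z)/R\le R/8$. Since $|\nabla\psi|\le R/2$ on $B_{2R}$, we have $\psi(\cdot,t)\ge\psi(z)/2$ on $B(x,\rho)$. By (2.5) and (6.2),
$$|u(z)|\le\frac R{\psi(z)}\Big(A+\psi(z)^2e^{-c_0\psi(z)/2}\Big)\le\frac{2AR}{\psi(z)}.$$

*Case 2: $\psi(z)<\psi_1$.* Since $|u(z)|>\varepsilon_0$, we have $|x|\ge D\ge R/2$. Since $\psi(z)>0$, we have $g(s)>D^2/R^2\ge1-4\theta$. Hence $1\le\sqrt s\le1+2\sqrt\theta$.

Put $r=\Lambda/R\le\theta$ and $x'=x-2rx/|x|$. On $[s,s+r^2]$ we have $|g'|\le3\sqrt\theta$. For $y\in B(x',r)$ we have
$$|y|^2\le|x|^2-r|x|\le|x|^2-\Lambda/2 .$$
Thus, for such $y$ and for $t'\in[t-r^2,t]$, writing $s'=1-t'\le2$,
$$8s'\psi(y,t')\ge8s\psi(z)-3\sqrt\theta\,\Lambda^2+\Lambda/2\ge\Lambda/4 .$$
So $\psi\ge\Lambda/64$ on $B(x',r)\times[t-r^2,t]$, and (6.2) gives $r^2|\omega|\le e^{-K}$ there. Since $|x'-x|/r=2\le A$, Proposition 4.1 applies to $u^{z,r}$. It yields
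$$|u(z)|\le1/r=R/\Lambda\le R/\psi(z).$$

This proves (6.1). By continuity, $F(R)\le N$ for $R=(1+2\theta)D$. For this $R$, and for $|x|\le(1+\theta)D$ and $-3\theta^2\le t\le0$, we have $g(s)\ge1-4\theta^4$. Hence $R^2g(s)-|x|^2\ge2\theta D^2$, and $\psi\ge\theta D^2/8$. We conclude that
$$|u|\le\varepsilon_0+\frac{16N}{\theta D}\le2\varepsilon_0 .\qquad∎$$

**Proposition 6.2.** *Let $\delta=1/\exp\exp(K^C)$ with $C=C(d)$ large. If $\omega(\cdot,0)$ is $\delta$-negligible on $B_5$, then $|u(\cdot,0)|\le1/\delta$ on $B_1$.*

*Proof.* For small $\sigma$, the set $B_1\times[-\sigma^2,0]$ contains at least $c\sigma^{-d}$ cells. By Lemma 2.5, at most $A^C\sigma^{2-d}$ of them are bad. So for some $\sigma=A^{-C}$ there is $y\in B_1$ with
$$|u|\le1/\sigma\quad\text{on }B(y,\sigma/2)\times[-\sigma^2,0].$$

Define
$$\rho_j=(1+\theta)^j\,\frac\sigma2,\qquad\ell_j=\theta^j\,\frac\sigma{2D_0}.$$
Let $n$ be the first index with $\rho_n\ge2$. Then $n\le C\theta^{-1}\log(4/\sigma)\le K^C$, so $1/\ell_n\le\exp(K^C)$. Our choice of $\delta$ therefore ensures $\delta\le\ell_n\exp(-64/\ell_n^2)$.

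We claim that, for $0\le j\le n$,
$$|u|\le\varepsilon_0/\ell_j\quad\text{on }B(y,\rho_j)\times[-3\ell_j^2,0].$$
This holds for $j=0$. Suppose it holds for some $j<n$. We apply Lemma 6.1 to $u^{(y,0),\ell_j}$ with $D=\rho_j/\ell_j\in[D_0,2/\ell_n]$. The hypothesis on the final vorticity holds because $B(y,2\rho_j)\subset B_5$ and $\delta/\ell_j\le e^{-16D^2}$. Since $2\varepsilon_0/\ell_j\le\varepsilon_0/\ell_{j+1}$, the lemma gives the claim for $j+1$.

Finally, $B(y,\rho_n)\supset B_1$ and $\varepsilon_0/\ell_n\le1/\delta$. ∎

## 7. Proofs of the theorems

**Proof of Theorem C.** By (2.1) and the embedding $X_{p,\infty}\subset X_{\infty,\infty}$, the hypotheses on $S_ru$ in §5 and §6 hold with $CA$ in place of $A$. Let $\delta\le1/5$ be given by Proposition 5.1 if $p<\infty$, and by Proposition 6.2 if $p=\infty$. In all cases $\delta^{-3}\le\exp^{(k-1)}(A^C)$, so we may take $\kappa\le\delta^3$.

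Put $r=\lambda/\delta\le\delta^2\sqrt T$. Then $u^{(x_0,T),r}$ is regular on $[-20,0]$. Let $\tilde\omega$ be its vorticity. At the points corresponding to those where (1.2) holds,
$$|S_\delta\tilde\omega(\cdot,0)|\le r^2\kappa/\lambda^2\le\delta .$$
If $p<\infty$, Proposition 5.1 gives $\|u(T)\|_\infty\le2/r\le1/\lambda$. If $p=\infty$, note that $5r\le\lambda/\kappa$. Proposition 6.2 then gives $|u(\cdot,T)|\le1/(\delta r)=1/\lambda$ on $B(x_0,r)\supset B(x_0,\lambda)$. ∎

**Counting scales.** Assume the norm bound of Theorem C, and fix $t\in(0,T]$. Every dyadic $\lambda$ with $\|u(t)\|_\infty^{-1}<\lambda\le\kappa\sqrt t$ must satisfy $\lambda^2\|S_\lambda\omega(t)\|_\infty>\kappa$. By (2.2) and Young's inequality for sequences, there are at most $(C\|u(t)\|_{X_{\infty,q}}/\kappa)^q$ such $\lambda$. Hence, for $1\le q<\infty$,
$$\log\big(\kappa\sqrt t\,\|u(t)\|_\infty\big)\le1+\big(C\kappa^{-1}\|u(t)\|_{X_{\infty,q}}\big)^q .\tag{7.1}$$

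**Proof of Theorem A.** The space $X_{p,q}$ embeds in both $X_{p,\infty}$ and $X_{\infty,q}$. So (7.1) gives
$$\sqrt t\,\|u(t)\|_\infty\le\kappa^{-1}\exp\big(1+(CA/\kappa)^q\big)\le\exp^{(k)}(A^{C}).$$
The derivative bounds follow from Lemma 2.1 after rescaling.

Let $C$ be the exponent just obtained, and put $c=1/(2C)$. Suppose that $u$ blows up at $T$ and that the upper limit in the theorem is finite. Then, for some $t_0<T$ and some $C'$,
$$\|u(t)\|_{X_{p,q}}\le C'\Big(\log^{(k)}\frac1{T-t}\Big)^c\qquad(t_0\le t<T).$$
Applying the bound on $[t_0,t]$ gives $\|u(t)\|_\infty\le(T-t)^{-1/4}$ for $t$ close to $T$. This contradicts (1.1). ∎

**Proof of Theorem B.** We may assume $A\ge2$. By Lemma 2.2 and rescaling, $\sup_x\int_{B(x,1)}|u(t)|^2$ is bounded for $T/2\le t<T$.

For a test function $\chi$, the kernel of $f\mapsto\chi*\mathbb P\operatorname{div}f$ is $O((1+|x|)^{-d-1})$. The equation thus shows that $\partial_t(\chi*u)$ is bounded on $\mathbb R^d\times[T/2,T)$. So $u(T)$ exists, and $\chi*u(t)\to\chi*u(T)$ uniformly on $\mathbb R^d$. By the Fatou property of Besov spaces, $u(T)\in\dot B^{-1}_{\infty,\infty}$. Let $\kappa$ be the constant of Theorem C for $p=\infty$.

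*Part 1.* Convergence to zero in distributions implies locally uniform convergence after convolution with $\nabla\mu$. So for some $\lambda=r_n<\kappa\sqrt{T/2}$,
$$\lambda^2|S_\lambda\omega(\cdot,T)|\le\kappa/2\quad\text{on }B(x_0,\lambda/\kappa).$$
The same inequality holds with $\kappa$ in place of $\kappa/2$ at all times $T'<T$ close to $T$. For all these times, Theorem C gives $|u(\cdot,T')|\le1/\lambda$ on $B(x_0,\lambda)$.

*Part 2.* By (2.2), some dyadic $\lambda<\kappa\sqrt{T/2}$ satisfies $\lambda^2\|S_\lambda\omega(T)\|_\infty\le\kappa/2$. The same argument gives $\|u(T')\|_\infty\le1/\lambda$ for all $T'$ close to $T$.

*Part 3.* Insert (1.1) into (7.1). ∎
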